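\documentclass[12pt,leqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath,hyperref}

\def\Z{{\mathbb Z}}
\def\Qq{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\Fp{{\mathbb F}_p}
\def\OO{{\mathcal O}}
\def\oo{{\mathfrak o}}
\def\pp{{\mathfrak p}}
\def\qq{{\mathfrak q}}
\def\el{{\mathfrak l}}
\def\ee{{\mathbf e}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title[Cohen-Eisenstein series modulo primes]
{Cohen-Eisenstein series modulo primes and indivisibility of $L$-values of quadratic twists}
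\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no odd prime divides all Fourier coefficients of a Cohen-Eisenstein series.
More generally, for every totally real field, every character $\psi$ of finite order,
every $r\geq 1$ and every odd prime $p$, the value $L(1-r,\psi\chi)$ is a $p$-adic unit
for infinitely many quadratic characters $\chi$.
Nothing is assumed about the constant term, so irregular primes are included.
As an application we determine, at all primes larger than twice the weight,
the exact denominators of Siegel-Eisenstein series and of the associated
generalized Cohen-Eisenstein series in every degree.
\end{abstract}

\maketitle

\section{Introduction}\label{s:introduction}
\subsection{}
For an integer $r\geq 2$, Cohen~\cite{Co} constructed a modular form
$\sum_{m\geq 0}H(r,m)e^{2\pi\sqrt{-1}m\tau}$ of weight $r+\frac12$.
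Its constant term is $\zeta(1-2r)$, and $H(r,|D|)=L(1-r,\chi_D)$ for each fundamental
discriminant $D$ with $(-1)^rD>0$.
Arakawa~\cite{Ar} extended this series to higher degree, where it corresponds to the first
Fourier-Jacobi coefficient of a Siegel-Eisenstein series.
Hayashida~\cite{Hay} proved Maass relations for these generalized Cohen-Eisenstein series
in degree two and three.
Such relations connect indices which differ by square factors.
They do not compare different quadratic fields, and they leave the following question open:
\textit{can an odd prime $p$ divide $L(1-r,\chi_D)$ for all $D$?}

The question arises in several places.
Siegel~\cite{Si} and B\"ocherer~\cite{Bo} bounded the denominator of the Siegel-Eisenstein series
by a product of Bernoulli numbers.
In even degree, the bound is sharp at a large prime $p$ provided that the answer is negative.
If $p$ divides $\zeta(1-2r)$, then Cohen's series is congruent to a cusp form
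(cf.~\cite{DG}, and \cite{KN} for degree two), and one needs the negative answer to know that
this congruence is not $0\equiv0$.
Finally, the same question for $r=1$ asks for imaginary quadratic fields with class number prime to $p$.

The last problem has a long history.
Hartung~\cite{Har} solved it by the class number relation, and Naito~\cite{Na} treated
totally real base fields $F$ under a hypothesis on $\zeta_F(-1)$.
Kohnen and Ono~\cite{KO} gave a quantitative result, and Wiles~\cite{Wi15} allowed local conditions
subject to some restrictions.
Ono~\cite{On} and Byeon~\cite{By} dealt with real quadratic fields by means of Cohen's series
of special weights.
Bruinier~\cite{Br} developed a method for arbitrary weight, which applies to all but finitely many $p$.
To our knowledge, every method which is available for general $r$ starts from one coefficient,
usually the constant term, which is known in advance to be prime to $p$.
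At an irregular prime no such coefficient is at hand.

In this paper we answer the question for all $r$ and all odd $p$.
The proof works over any totally real field and for any character.

\subsection{}
We now state the results.
Let $F$ be a totally real number field and let $p$ be an odd prime.
A \textit{character} means a Hecke character of $F$ of finite order.
If the order of a character $\eta$ is prime to $p$, we write $A_\eta$ for the $\eta$-component
of the $p$-class group of the field cut out by $\eta$ (see \S\ref{ss:class_groups}).

\begin{theorem}\label{thm:class}
Let $\psi$ be a character of order prime to $p$.
Let $\Sigma$ be a finite set of finite places of $F$, and for each $v\in\Sigma$ let $\chi_v^0$
be a character of $F_v^\times$ of order $1$ or $2$.
Then there are infinitely many quadratic characters $\chi$ with the following properties:
\begin{enumerate}
\item $\psi\chi$ is totally odd, and $\chi_v=\chi_v^0$ for all $v\in\Sigma$,
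\item $A_{\psi\chi}=0$, and $L(0,\psi^{-1}\chi)$ is a $p$-adic unit.
\end{enumerate}
\end{theorem}

We prove this theorem in \S\ref{s:thm:class}.
Combined with the Kummer congruences it yields the following.

\begin{theorem}\label{thm:Lvalue}
Let $\psi$ be any character and let $r\geq1$.
Then $L(1-r,\psi\chi)$ is a $p$-adic unit for infinitely many quadratic characters $\chi$.
Moreover, $\chi$ can be prescribed at any finite set of primes which divide neither $p$
nor the conductor of $\psi$.
In particular, for each $r\geq 2$ and each odd prime $p$, the number $H(r,|D|)$ is a $p$-adic unit
for infinitely many fundamental discriminants $D$.
\end{theorem}

\begin{cor}\label{cor:K}
For each $r\geq2$ there are infinitely many quadratic extensions $F'/F$ such that
$K_{2r-2}(\oo_F)\otimes\Z_p\rightarrow K_{2r-2}(\oo_{F'})\otimes\Z_p$ is an isomorphism.
\end{cor}

Next we turn to higher degree.
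Let $n\geq 1$ and let $k>n+2$ be even.
Let $E_k^{(n+1)}$ be the Siegel-Eisenstein series of weight $k$ and degree $n+1$ with constant term $1$.
As in \cite[\S4.3]{Hay}, the generalized Cohen-Eisenstein series $\mathcal H^{(n)}_{k-\frac12}$
is the form in the plus-space which corresponds to the first Fourier-Jacobi coefficient of $E_k^{(n+1)}$.
For $N\geq0$ we put
\begin{eqnarray*}
 Z_{k,N}&:=&\zeta(1-k)\prod_{i=1}^{[N/2]}\zeta(1-2k+2i).
\end{eqnarray*}

\begin{theorem}\label{thm:denominator}
Let $p>2k$ be a prime.
Then each of the two series
\[
 Z_{k,n+1}\,\mathcal H^{(n)}_{k-\frac12}\qquad\mbox{and}\qquad Z_{k,n+1}\,E_k^{(n+1)}
\]
has $p$-integral Fourier coefficients and is not zero modulo $p$.
Hence the least common denominators of the Fourier coefficients of $\mathcal H^{(n)}_{k-\frac12}$
and of $E_k^{(n+1)}$ contain exactly the same power of $p$ as $Z_{k,n+1}$.
\end{theorem}

The integrality in this theorem is due to B\"ocherer~\cite{Bo}.
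The non-vanishing is elementary for even $n$, and it rests on Theorem~\ref{thm:Lvalue} for odd $n$.

\begin{cor}\label{cor:congruence}
Let $k\geq 4$ be even and let $p>2k$ be a prime which divides the Bernoulli number $B_{2k-2}$.
Then Cohen's series of weight $k-\frac12$ is congruent modulo $p$ to a cusp form in the Kohnen plus-space,
and $Z_{k,2}E_k^{(2)}$ is congruent modulo $p$ to a cusp form in the Maass space.
Neither cusp form vanishes modulo $p$.
\end{cor}

The last four statements are proved in \S\ref{s:applications}.

Let us sketch the proof of Theorem~\ref{thm:class}.
Suppose that the least rank $s$ of the groups $A_{\psi\chi}$ is positive.
We twist $\psi$ by a character $\delta$ of order $p$ which ramifies at exactly $s$ primes,
and we construct an Eisenstein series of weight $\frac32$ with character $\psi\delta$.
Genus theory shows that this series is divisible by $(1-\zeta_p)^s$.
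The main point is that, because $s$ is minimal, the reduction of the quotient has
\textit{no level at the $s$ auxiliary primes}.
It therefore has a non-zero coefficient in a finite range which does not depend on these primes.
But the Chebotarev density theorem allows us to choose the primes so that all coefficients
in this range vanish.

\vspace{0.3cm}
\noindent
\textit{Remark 1.1}

Several ingredients are borrowed.
The use of derivatives of $L$-values at split auxiliary primes to detect the rank of a class group
goes back to Kolyvagin; see Kurihara~\cite{Ku}.
Killing a Selmer group by auxiliary primes is also the basis of the induction of W.~Zhang~\cite{Zh}.
Kohnen and Ono~\cite{KO} applied Sturm's bound to indivisibility problems,
and our treatment of series supported on squares (Lemma~\ref{lemma:local_l}) is a local form
of an argument of Bruinier~\cite{Br}.
The deepest input is the formula of Wiles and Dasgupta-Kakde for the order of $A_\eta$
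(Theorem~\ref{thm:WDK}).

\vspace{0.3cm}
\noindent
\textit{Remark 1.2}

We do not treat $p=2$.
The Cohen-Lenstra heuristics suggest that the characters in Theorem~\ref{thm:class}
have positive density, and our method does not show this.
\vspace{0.5cm}

The plan of the paper is the following.
Sect.~2 fixes the notation.
In Sect.~3 we obtain a version of Sturm's bound which ignores auxiliary level.
In Sect.~4 we compute the valuations of twisted $L$-values and choose the auxiliary primes.
The Eisenstein series are constructed in Sect.~5.
Sect.~6 contains the proof of Theorem~\ref{thm:class}, and Sect.~7 the proofs of the other results.
Some local integrals are evaluated in the appendix, Sect.~8.

\section{Notation and definitions}

We fix embeddings of $\overline{\Qq}$ into $\C$ and into $\overline{\Qq}_p$.

$\ord$ : the valuation of $\overline{\Qq}_p$ with $\ord p=1$

$\varpi:=1-\zeta_p$, where $\zeta_p$ is a primitive $p$-th root of unity

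$\oo$, $\A$, $d$ : the ring of integers, the adele ring and the degree of $F$

$\oo_v$, $\pp_v$, $q_v$ : the valuation ring, its maximal ideal and the norm of a finite place $v$

$K_v:=\SL_2(\oo_v)$

$w:=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and
$n(b):=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$

$R(g)$ : the right translation by $g$

$\ee=\prod_v\ee_v$ : the character of $F\backslash\A$ with $\ee_v(x)=e^{2\pi\sqrt{-1}x}$ at the real places

$\omega$ : the Teichm\"uller character of $F$

$\chi_\xi$ : the character attached to $F(\sqrt\xi)/F$

$F_\eta$ : the cyclic extension of $F$ cut out by a character $\eta$

$L(s,\eta)$ : the primitive $L$-function of $\eta$, without gamma factors.

\noindent
An algebraic number $x$ is called \textit{integral} if $\ord x\geq0$, and a \textit{unit} if $\ord x=0$.
We identify characters with Galois characters, so that primes correspond to arithmetic Frobenius elements.

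\subsection{Class groups}\label{ss:class_groups}
Let $\eta$ be a character of order prime to $p$, and put $\OO:=\Z_p[\eta]$.
This ring is unramified over $\Z_p$, and it does not change under quadratic twists of $\eta$.
Let $K\supset F_\eta$ be an abelian extension of $F$ of degree prime to $p$.
For a $\Gal(K/F)$-module $X$ we write $X^\eta$ for the $\eta$-eigenspace of $X\otimes_\Z\OO$.
We put
\begin{eqnarray*}
 A_\eta\ :=\ \Cl(K)^\eta,&\quad&\rk(\eta)\ :=\ \dim_{\OO/p}A_\eta/pA_\eta .
\end{eqnarray*}
These do not depend on $K$.
For a prime $\qq$ of $F$, let $[\qq]_\eta\in A_\eta$ be the $\eta$-component of the class of a prime
of $K$ above $\qq$.
It is well defined up to $\OO^\times$, and it is zero unless the local character $\eta_\qq$ is trivial.

\begin{theorem}[Wiles, Dasgupta-Kakde]\label{thm:WDK}
Let $\eta\neq\omega$ be a totally odd character of a totally real field, of order prime to $p$. Then
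\begin{eqnarray*}
 \len_\OO A_\eta&=&\ord L(0,\eta^{-1}).
\end{eqnarray*}
\end{theorem}

Wiles~\cite{Wi90a,Wi90b} proved this when $\eta_v\neq1$ for all $v|p$.
In general it is the $\eta$-component of Kurihara's formula for the Fitting ideal of the minus
class group, which is proved in~\cite{DK}.

For $\eta$ as in Theorem~\ref{thm:WDK}, Dirichlet's unit theorem gives $(\oo_K^\times)^\eta=0$.
We put
\begin{eqnarray*}
 V(K)&:=&\{a\in K^\times\,|\,(a)\mbox{ is the $p$-th power of an ideal}\}/K^{\times p}.
\end{eqnarray*}
Then $V(K)^\eta$ is isomorphic to the $p$-torsion of $A_\eta$, so that it has dimension $\rk(\eta)$.
If $\mathfrak m$ is a square-free ideal of a number field $K$, the ray class group
$\Cl_{\mathfrak m}(K)$ lies in an exact sequence
\begin{equation}\label{eq:ray}
 V(K)\rightarrow(\oo_K/\mathfrak m)^\times\otimes\Fp\rightarrow
 \Cl_{\mathfrak m}(K)\otimes\Fp\rightarrow\Cl(K)\otimes\Fp\rightarrow0 .
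\end{equation}

\subsection{Hilbert modular forms}
We regard a holomorphic Hilbert modular form of parallel weight $k$ for a congruence subgroup
of $\SL_2(F)$ as a function on $\SL_2(F)\backslash\SL_2(\A)$.
If $k$ is half-integral, we replace $\SL_2(\A)$ by its metaplectic cover.
The \textit{Fourier coefficients} of $f$ are those of the classical expansion
\begin{eqnarray*}
 f(z)&=&\sum_\xi a_f(\xi)\,e^{2\pi\sqrt{-1}\Tr(\xi z)},
\end{eqnarray*}
where $\xi$ is zero or totally positive.
For integral $k$, let $M_k$ be the space of forms of weight $k$ and of arbitrary level
with algebraic Fourier coefficients.
This space is stable under $R(g)$ for all finite adelic $g$, and the coefficients of each $f\in M_k$
lie in a number field and have bounded denominators (cf.~\cite{Sh78,Ra}).
For $0\neq f\in M_k$ we define
\[
 \ord f:=\min_\xi\ord a_f(\xi),\qquad
 t(f):=\min\{\Tr\xi\,|\,\ord a_f(\xi)=\ord f\}.
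\]
Since the group ring of the additive group $F$ over $\overline{\mathbb F}_p$ is a domain, we have
\[
 \ord(f_1f_2)=\ord f_1+\ord f_2,\qquad t(f_1f_2)=t(f_1)+t(f_2).
\]
The same definitions and identities apply to forms of half-integral weight whose coefficients
are integral and include a unit.
For forms with integral coefficients, $f_1\equiv f_2$ means that $f_1-f_2$ has no unit coefficient.

\section{Hilbert modular forms modulo $p$}
This section leads to Proposition~\ref{prop:sturm}.
We begin with two facts which are well known for $F=\Qq$.
We include their proofs, because our levels are divisible by $p$.

Both rely on the following results of Rapoport~\cite{Ra} and Deligne-Pappas~\cite{DP}.
If $N\geq3$ is prime to $p$, then the connected Hilbert modular variety of principal level $N$
has a model over $\overline{\Z}_p$ on which $\SL_2(\oo/N)$ acts.
Its special fibre is normal and irreducible, and it has projective toroidal compactifications.
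A form $f\in M_k$ of this level with $\ord f=0$ reduces to a non-zero section of the $k$-th power
of the Hodge line bundle $\mathcal L$ on such a compactification.

\begin{lemma}\label{lemma:invariance}
Let $v\nmid p$ be a finite place and let $g\in\SL_2(F_v)$.
Then $\ord R(g)f=\ord f$ for any $0\neq f\in M_k$.
\end{lemma}
\begin{proof}
First assume that the level of $f$ is prime to $p$.
Then $\ord f$ is the order of $f$ along the irreducible special fibre, so it is invariant under $K_v$.
The operator $R(n(b))$ with $b\in F_v$ multiplies the coefficients by roots of unity.
These elements generate $\SL_2(F_v)$.

For $j\geq0$ let $\mathcal K_j$ be the field of quotients of forms of equal weight,
with algebraic coefficients, whose principal level is $p^j$ times a number prime to $p$.
It is finite over $\mathcal K_0$, which is the fixed field of $\SL_2(\oo/p^j)$,
and $\ord$ is a valuation on it.
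By the first case, $\SL_2(F_v)$ permutes the finitely many extensions of $\ord|_{\mathcal K_0}$
to $\mathcal K_j$.
This action is trivial, because $\SL_2(F_v)$ is generated by divisible subgroups.
Hence $\ord R(g)f-\ord f$ is the same for all non-zero $f\in M_k$.
It follows that this difference is a homomorphism $\SL_2(F_v)\rightarrow\R$.
The group is perfect, so the homomorphism is zero.
\end{proof}

\begin{lemma}\label{lemma:sturm}
For any open subgroup $U$ of $\prod_{v<\infty}K_v$ there is a constant $C_U$ such that
$t(f)\leq C_Uk$ for all $k$ and all non-zero $f\in M_k$ fixed by $U$.
\end{lemma}
\begin{proof}
Let $U_0$ be the principal congruence subgroup of a fixed level $N\geq3$ prime to $p$.
We may assume $U\subset U_0$.
As in Sturm~\cite{St}, we use $t(f)\leq t\bigl(\prod_{g\in U_0/U}R(g)f\bigr)$ to reduce to $U=U_0$.
We may also assume $\ord f=0$.
Take a projective toroidal compactification of the special fibre whose cone decomposition
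at the cusp $\infty$ contains the ray defined by the linear form $\Tr$.
Let $Y$ be the boundary divisor attached to this ray.
The order $m$ of the reduction of $f$ along $Y$ is a fixed positive multiple of $t(f)$.
For an ample divisor $H$ we have $m\,(Y\cdot H^{d-1})\leq k\,(\mathcal L\cdot H^{d-1})$.
This proves the lemma.
\end{proof}

For $v\nmid2$ we regard $K_v$ as a subgroup of the metaplectic group in the usual way.

\begin{prop}\label{prop:sturm}
Let $U=\prod_vU_v$ be an open subgroup of $\prod_{v<\infty}K_v$.
Let $Q$ be a finite set of primes $\qq\nmid 2$ with $U_\qq=K_\qq$, and put $K_Q:=\prod_{\qq\in Q}K_\qq$.
Let $h$ be a form of weight $\frac32$ such that
\begin{enumerate}
\item the coefficients of $h$ are integral, and one of them is a unit,
\item $h^2$ is fixed by $U_v$ for all finite $v\notin Q$,
\item $R(g)h$ has integral coefficients and $R(g)h\equiv h$, for all $g\in K_Q$.
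\end{enumerate}
Then $t(h)\leq\frac32C_U$.
\end{prop}
\begin{proof}
Let $K'$ be the stabilizer of $h^2$ in $K_Q$, and let $m$ be its index.
The form $f:=\prod_{g\in K_Q/K'}R(g)h^2$ lies in $M_{3m}$ and is fixed by $U$.
By (3) we have $f\equiv h^{2m}$.
Therefore $2m\,t(h)=t(f)\leq3m\,C_U$.
\end{proof}

\section{$L$-values twisted by characters of order $p$}

\subsection{Genus theory}
Let $Q$ be a non-empty finite set of primes of $F$ not dividing $p$.
Let $\delta$ be a character of order $p$ which ramifies exactly at the primes in $Q$.
Then $q_\qq\equiv1\bmod p$ for $\qq\in Q$, and $F_\delta$ is totally real.
Let $\eta\neq\omega$ be a totally odd character of order prime to $p$, and let $K$ be as in
\S\ref{ss:class_groups}.
We put
\begin{eqnarray*}
 Q_\eta&:=&\{\qq\in Q\,|\,\eta_\qq=1\}.
\end{eqnarray*}
Let $\mathfrak m$ be the product of the primes of $K$ above $Q$.
For each of these primes, the decomposition group acts trivially on the multiplicative group
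of the residue field modulo $p$-th powers, because $q_\qq\equiv1\bmod p$.
Hence the $\eta$-component of the first map in (\ref{eq:ray}) has the form
\begin{equation}\label{eq:loc}
 V(K)^\eta\longrightarrow(\OO/p)^{Q_\eta}.
\end{equation}

\begin{prop}\label{prop:genus}
There is an integer $e(\eta)\geq0$ such that
\begin{eqnarray*}
 \ord L(0,\eta^{-1}\delta^{-1})&=&\bigl(|Q_\eta|+e(\eta)\bigr)\ord\varpi .
\end{eqnarray*}
It has the following properties.
\begin{enumerate}
\item If $e(\eta)=0$, then the classes $[\qq]_\eta$ with $\qq\in Q_\eta$ generate $A_\eta$.
\item If these classes generate $A_\eta$ and the map {\rm(\ref{eq:loc})} is surjective, then $e(\eta)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
We put $K':=KF_\delta$, $\Delta:=\Gal(K'/K)=\langle\sigma\rangle$, $A:=A_\eta$ and $A':=\Cl(K')^\eta$.
Here we use $\Gal(K'/F)=\Gal(K/F)\times\Delta$.
The restriction of $\eta$ to $F_\delta$ is totally odd and differs from the Teichm\"uller character.
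Theorem~\ref{thm:WDK} over $F_\delta$ and over $F$ gives
\begin{eqnarray*}
 \len A'-\len A&=&\sum_{j=1}^{p-1}\ord L(0,\eta^{-1}\delta^j).
\end{eqnarray*}
The $p-1$ values on the right are conjugate over the fraction field of $\OO$.
So the sum equals $\ord L(0,\eta^{-1}\delta^{-1})/\ord\varpi$.

Let $L$ be the maximal abelian $p$-extension of $K$ which is unramified outside $Q$ and whose
inertia groups have order at most $p$.
It is also the maximal unramified $p$-extension of $K'$ which is abelian over $K$.
Since $\Delta$ is cyclic and $\eta\neq1$, we have
\[
 A'/(\sigma-1)A'=\Gal(L/K')^\eta=\Gal(L/K)^\eta .
\]
Because $(\oo_K^\times)^\eta=0$, class field theory gives an exact sequence
\[
 0\rightarrow(\OO/p)^{Q_\eta}\rightarrow A'/(\sigma-1)A'\stackrel{N}{\longrightarrow}A\rightarrow0,
\]
where $N$ is the norm.
This proves the formula, with $e(\eta):=\len(\sigma-1)A'$.

We also have $(\oo_{K'}^\times)^\eta=0$.
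Hence the $\eta$-component of the group of principal ideals of $K'$ is $(K'^\times)^\eta$,
and its first cohomology group for $\Delta$ vanishes by Hilbert's Theorem 90.
So the submodule $A'^\Delta$ of invariants is generated by the $\eta$-components of the ideals of $K$
and of the primes of $K'$ above $Q$. It follows that
\begin{eqnarray*}
 N(A'^\Delta)&=&pA+\sum_{\qq\in Q_\eta}\OO\,[\qq]_\eta .
\end{eqnarray*}
If $e(\eta)=0$, then the left side is $N(A')=A$, and Nakayama's lemma gives (1).

We have $A'/(p,\sigma-1)A'=(\Cl_{\mathfrak m}(K)\otimes\Fp)^\eta$.
If (\ref{eq:loc}) is surjective, then by (\ref{eq:ray}) the norm maps this group
isomorphically onto $A/pA$.
Under the assumptions of (2), $A'^\Delta$ therefore maps onto $A'/(p,\sigma-1)A'$.
Nakayama's lemma for the local ring $\OO[\Delta]$ shows $A'=A'^\Delta$, that is, $e(\eta)=0$.
\end{proof}

\subsection{Choice of the auxiliary primes}
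We now make $e$ vanish for one character, and keep it positive for finitely many of its twists.

\begin{prop}\label{prop:primes}
Let $\psi\neq\omega$ be a totally odd character of order prime to $p$ with $s:=\rk(\psi)\geq1$.
Let $\mathcal T$ be a finite set of totally even quadratic characters $\chi$ such that
$\chi$ is not a power of $\psi$, $\psi\chi\neq\omega$ and $A_{\psi\chi}\neq0$.
Then there are a set $Q$ of $s$ primes, disjoint from any given finite set, and a character $\delta$
of order $p$ ramified exactly at $Q$, such that
\[
 Q_\psi=Q,\qquad e(\psi)=0,\qquad e(\psi\chi)\geq1\ \mbox{ for all }\chi\in\mathcal T .
\]
\end{prop}
\begin{proof}
Let $K$ be the composite of $F_\psi$, $F(\zeta_p)$ and the fields $F_\chi$ with $\chi\in\mathcal T$.
The order of $G:=\Gal(K/F)$ is prime to $p$.
We say that an $\Fp[G]$-module has \textit{type} $\eta$ if all characters occurring in it
are conjugate to $\eta$ over $\Fp$.
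We consider the following elementary abelian $p$-extensions of $K$, which are Galois over $F$.
\begin{itemize}
\item[$H_\eta$ :] the unramified extension whose Galois group is the part of type $\eta$
 of $\Cl(K)\otimes\Fp$. This group is isomorphic to $A_\eta/pA_\eta$.
\item[$L_1$ :] the extension generated by the $p$-th roots of the part of type $\psi$ of $V(K)$.
 Its Galois group has type $\omega\psi^{-1}$.
\item[$L_2$ :] the composite of $K(\sqrt[p]{V(F)})$ and the fields $H_{\psi\chi}$ with $\chi\in\mathcal T$.
 Only the types $\omega$ and $\psi\chi$ occur in its Galois group.
\end{itemize}
The character $\omega\psi^{-1}$ is totally even, while $\psi$, $\omega$ and $\psi\chi$ are totally odd.
The conjugates of $\psi$ are powers of $\psi$, so they differ from each $\psi\chi$.
They also differ from $\omega$, which is its own only conjugate.
Hence no type occurs in two of the extensions $H_\psi$, $L_1$, $L_2$, and
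\begin{eqnarray*}
 \Gal(H_\psi L_1L_2/K)&=&\Gal(H_\psi/K)\times\Gal(L_1/K)\times\Gal(L_2/K).
\end{eqnarray*}
On each of the first two factors, $\Fp[G]$ acts through the field $\OO/p$, and the dimension is $s$.
Choose bases $a_1,\dots,a_s$ and $b_1,\dots,b_s$ of these two factors.
By the Chebotarev density theorem there are distinct primes $\qq_1,\dots,\qq_s$ of $F$,
outside the given finite set and prime to $p$, which split completely in $K$,
and such that $(a_i,b_i,1)$ is a Frobenius element at $\qq_i$.
We put $Q:=\{\qq_1,\dots,\qq_s\}$. Then $Q_\psi=Q$.

Each element of $V(F)$ is a $p$-th power at $\qq_i$.
By (\ref{eq:ray}) for the field $F$, there is a character $\delta_i$ of order $p$ ramified exactly at $\qq_i$.
We put $\delta:=\prod_i\delta_i$.

The classes $[\qq_i]_\psi$ generate $A_\psi$, by the choice of the $a_i$.
Suppose that an element of type $\psi$ in $V(K)$ is a $p$-th power at all primes above $Q$.
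Then its $p$-th root is fixed by all $G$-conjugates of the $b_i$, so the element is trivial.
Thus (\ref{eq:loc}) is injective for $\eta=\psi$.
Both sides have dimension $s$, so the map is surjective.
Proposition~\ref{prop:genus} (2) gives $e(\psi)=0$.

For $\chi\in\mathcal T$, all classes $[\qq_i]_{\psi\chi}$ lie in $pA_{\psi\chi}$.
Since $A_{\psi\chi}\neq0$, Proposition~\ref{prop:genus} (1) gives $e(\psi\chi)\geq1$.
\end{proof}

\section{Eisenstein series of weight $\frac32$}\label{s:eisenstein}
Here we construct the analogues of Cohen's series which we need, and compute their coefficients
up to integral factors.
The calculation is of a standard kind (cf.~\cite{Sh85}).
What matters is the dependence on the auxiliary primes.

\subsection{Local sections}\label{ss:sections}
Let $v$ be a finite place and let $\mu_v$ be a character of $F_v^\times$ of finite order.
We denote by $I_v$ the space of locally constant functions $\Phi$ on $F_v^2\setminus\{0\}$ such that
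\begin{equation}\label{eq:homogeneous}
 \Phi(ax,ay)=\mu_v(a)^{-1}|a|^{-1}\Phi(x,y)\qquad(a\in F_v^\times).
\end{equation}
We view $\Phi$ as a function on $\SL_2(F_v)$ through the bottom row.
We call $\Phi$ \textit{integral} if all its values are integral algebraic numbers.

Assume that $v$ divides neither $2$ nor the different of $F$.
We normalize the Haar measure by $\mbox{vol}(\oo_v)=1$, and for $\xi\in F_v^\times$ we put
\[
 G_v(b):=\int_{\oo_v}\ee_v(by^2)\,dy,\qquad
 W_\xi(\Phi):=\int_{F_v}G_v(b)\,\Phi(1,b)\,\ee_v(-\xi b)\,db .
\]
The second integral converges absolutely, since $|G_v(b)|=\max(1,|b|)^{-1/2}$.

\subsection{The Fourier expansion}\label{ss:expansion}
Let $\psi$ be a totally odd character of order prime to $p$.
Let $\Sigma$ be a finite set of finite places which contains the divisors of $2p$,
of the different and of the conductor of $\psi$.
We fix $c\geq1$ such that $1+\pp_v^c$ consists of squares for all $v\in\Sigma$, and we put
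\begin{eqnarray*}
 \Xi&:=&\{\xi\in F\,|\,\xi\mbox{ is totally positive and }\xi\in1+\pp_v^c\mbox{ for all }v\in\Sigma\}.
\end{eqnarray*}
Let $\el\notin\Sigma$ be a prime with $\psi(\el)\neq\omega(\el)$.
Let $\delta$ be a character of order $p$ whose set $Q$ of ramified primes is non-empty
and disjoint from $\Sigma\cup\{\el\}$.
We put $\mu:=\psi\delta$, $Q^+:=Q\cup\{\el\}$ and $S:=\Sigma\cup Q^+$.
The spaces $I_v$ are taken with respect to $\mu_v$.

\begin{prop}\label{prop:eisenstein}
There is a linear map $\Phi\mapsto E(\Phi)$ from $\bigotimes_{v\in Q^+}I_v$ to the space of
Hilbert modular forms of weight $\frac32$ with the following properties.
\begin{enumerate}
\item $R(g)E(\Phi)=E(R(g)\Phi)$ for $g\in\prod_{v\in Q^+}K_v$.
\item $E(\Phi)^2$ is fixed by $K_v$ for each finite $v\notin S$.
 For $v\in\Sigma$ it is fixed by an open subgroup $U_v\subset K_v$ which does not depend
 on $Q$, $\delta$ or $\Phi$.
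\item For $\Phi=\bigotimes_v\Phi_v$ we have
\begin{eqnarray*}
 E(\Phi)(z)&=&\sum_{\xi\in\Xi}u(\xi)\,L(0,\mu^{-1}\chi_\xi)
 \prod_{v\in Q^+}W_\xi(\Phi_v)\,e^{2\pi\sqrt{-1}\Tr(\xi z)} .
\end{eqnarray*}
Here the $u(\xi)$ are integral algebraic numbers which do not depend on $\Phi$.
The number $u(1)$ is a unit, and $u(\xi)=0$ unless $\xi\in\oo_v$ for all finite $v\notin S$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\rho$ be the Weil representation on the Schwartz space of $\A$, normalized by
$\rho(n(b))\varphi(y)=\ee(by^2)\varphi(y)$.
We choose $\varphi=\prod_v\varphi_v$, and the functions $\Phi_v$ for $v\notin Q^+$, as follows.
\begin{itemize}
\item For real $v$ we put $\varphi_v(y):=e^{-2\pi y^2}$ and $\Phi_v(x,y):=(x\sqrt{-1}+y)^{-1}$.
 This satisfies (\ref{eq:homogeneous}), because $\mu$ is totally odd.
\item For finite $v\notin\Sigma$, let $\varphi_v$ be the characteristic function of $\oo_v$.
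 If $v\notin S$, let $\Phi_v$ be equal to $1$ on $K_v$.
\item For $v\in\Sigma$, let $\varphi_v$ be the characteristic function of $1+\pp_v^c$.
 Let $\Phi_v(0,1)=0$, and let $\Phi_v(1,b)$ be the characteristic function of the lattice
 $\Lambda_v$ dual to $\pp_v^c$.
\end{itemize}
We extend each $\Phi_v$ to a function $\Phi_{v,\nu}$ which satisfies (\ref{eq:homogeneous})
with $|a|^{-\nu}$ in place of $|a|^{-1}$.
For $v\in\Sigma$ we keep the values at $(1,b)$, and for the other $v$ we keep the values
on the standard maximal compact subgroup.
With the upper triangular subgroup $B$ we put
\begin{eqnarray*}
 E(g,\nu)&:=&\sum_{\gamma\in B(F)\backslash\SL_2(F)}(\rho(\gamma g)\varphi)(0)\prod_v\Phi_{v,\nu}(\gamma g).
\end{eqnarray*}
This series converges for $\mbox{Re}\,\nu>\frac32$ and has weight $\frac32$.
It has the properties (1) and (2).
Indeed $\varphi_v$ is fixed by $K_v$ for $v\notin\Sigma$.
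For $v\in\Sigma$, the function $\Phi_{v,\nu}$ is fixed by an open subgroup which depends only on
$\Lambda_v$ and on the conductor of $\mu_v$, and this is the conductor of $\psi_v$.

We restrict $g$ to the archimedean places and use the Bruhat decomposition.
The term $\gamma=1$ vanishes, since $\Phi_v(0,1)=0$ for $v\in\Sigma$.
The $\xi$-th Fourier coefficient of the remaining sum is a product of local integrals
over $wn(b)$, $b\in F_v$.
For $v\in\Sigma$ the local integral is a non-zero constant times
$\int_{\Lambda_v}\ee_v((1-\xi)b)\,db$.
It vanishes unless $\xi\in1+\pp_v^c$, and it is constant on this set.
For the other finite $v$ we have $(\rho(wn(b))\varphi_v)(0)=G_v(b)$.
By Lemma~\ref{lemma:unramified}, the finite places outside $S$ contribute
\[
 \frac{L^S(\nu,\mu\chi_\xi)}{L^S(2\nu,\mu^2)}\prod_{v\notin S}P_{\xi,v}(\mu(v)q_v^{-\nu}),
\]
where $L^S$ means that the Euler factors at $S$ are omitted.
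The character $\mu\chi_\xi$ is ramified at each prime in $Q$.
In particular its $L$-function is entire, and the Fourier series continues holomorphically
to $\mbox{Re}\,\nu>\frac12$.
At $\nu=1$, the integral at a real place is a constant multiple of
$\int_\R(z_v+b)^{-3/2}e^{-2\pi\sqrt{-1}\xi_vb}\,db$.
It vanishes for $\xi_v<0$, and for $\xi_v>0$ it is a non-zero constant times
$\xi_v^{1/2}e^{2\pi\sqrt{-1}\xi_vz_v}$.
So $E(g,1)$ is holomorphic, and its coefficients are supported on $\Xi$ and grow polynomially.
Hence it is a modular form.

Finally we apply the functional equation.
The quotient of $L(1,\mu\chi_\xi)$ by $L(0,\mu^{-1}\chi_\xi)$ is a constant times a product
of local epsilon factors at the finite places.
For $v\notin\Sigma$ these factors are Gauss sums multiplied by roots of unity and powers of $q_v$,
so they are units.
For $v\in\Sigma$ the element $\xi$ is a local square.
Hence the epsilon factors and the Euler factors at $\Sigma$ are non-zero numbers independent of $\xi$.
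The Euler factors at $Q$ are trivial.
We define $E(\Phi)$ as $E(g,1)$ divided by all the constants which have appeared, including $L^S(2,\mu^2)^{-1}$.
Then (3) holds, where $u(\xi)$ is a unit times
\[
 N_{F/\Qq}(\xi)^{1/2}\,\bigl(1-\mu\chi_\xi(\el)q_\el^{-1}\bigr)\prod_{v\notin S}P_{\xi,v}(\mu(v)q_v^{-1}).
\]
This number is integral.
For $\xi=1$ it is congruent to $1-\psi(\el)\omega(\el)^{-1}$, so it is a unit.
\end{proof}

\section{Proof of Theorem~\ref{thm:class}}\label{s:thm:class}

\subsection{Reduction}
Let $\mathcal X$ be the set of characters $\chi$ with $\chi^2=1$ which satisfy condition (1)
of the theorem.
By weak approximation it is not empty, whatever the local conditions are.
We may therefore add further conditions.
We add one which forces $\psi\chi\neq\omega$ for all $\chi\in\mathcal X$.
Then the two assertions in condition (2) are equivalent, by Theorem~\ref{thm:WDK}.
Since added conditions can exclude any finite set of characters, it is enough to show that
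\begin{eqnarray*}
 s&:=&\min\{\rk(\psi\chi)\,|\,\chi\in\mathcal X\}
\end{eqnarray*}
is zero.

Assume $s\geq1$.
We replace $\psi$ by a twist $\psi\chi$ with $\chi\in\mathcal X$ at which the minimum is attained.
Then we enlarge $\Sigma$ so that it satisfies the assumption in \S\ref{ss:expansion}.
The character $\psi$ is now totally odd, and
\begin{equation}\label{eq:minimal}
 \rk(\psi)=s,\qquad\rk(\psi\chi_\xi)\geq s\ \mbox{ and }\ \psi\chi_\xi\neq\omega\quad\mbox{for all }\xi\in\Xi .
\end{equation}

\subsection{Choice of the data}
The order of the following choices is important.

A group is never the union of two proper subgroups.
So there is a prime $\el\notin\Sigma$ with $\psi(\el)\neq1$ and $\psi(\el)\neq\omega(\el)$.
We fix $\xi_0\in F_\el$ of valuation $-1$.

Let $U_\el\subset K_\el$ be the subgroup in Lemma~\ref{lemma:local_l}.
For $v\in\Sigma$ let $U_v$ be as in Proposition~\ref{prop:eisenstein}, and for the other finite places
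put $U_v:=K_v$.
The group $U:=\prod_vU_v$ is determined without reference to $Q$ or $\delta$.
We put
\begin{eqnarray*}
 \mathcal T&:=&\left\{\chi_\xi\,\left|\,\xi\in\Xi\cap\el^{-1},\ \xi\notin\oo,\
 \Tr\xi\leq\tfrac32C_U\right.\right\}.
\end{eqnarray*}
This set is finite.
Its elements are ramified at $\el$, so they are not powers of $\psi$.
By (\ref{eq:minimal}) we can apply Proposition~\ref{prop:primes}.
It gives a set $Q$ of $s$ primes outside $\Sigma\cup\{\el\}$ and a character $\delta$.
For $\xi\in\Xi$ we write $e_\xi:=e(\psi\chi_\xi)$ and $Q_\xi:=Q_{\psi\chi_\xi}$.
Since $\psi_\qq=1$ for $\qq\in Q$, the set $Q_\xi$ consists of the primes in $Q$ at which $\xi$ is a square.
We have
\begin{eqnarray}
 e_1&=&0,\label{eq:e1}\\
 e_\xi&\geq&1\quad\mbox{if }\chi_\xi\in\mathcal T,\label{eq:eT}\\
 e_\xi&\geq&1\quad\mbox{if }Q_\xi\neq Q.\label{eq:eQ}
\end{eqnarray}
The last inequality follows from Proposition~\ref{prop:genus} (1), because by (\ref{eq:minimal})
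the module $A_{\psi\chi_\xi}$ cannot be generated by fewer than $s$ elements.

\subsection{The form $h$}
For $\qq\in Q$ the character $\mu_\qq=\delta_\qq$ has order $p$.
Let $\Phi^0_\qq\in I_\qq$ be the function in Lemma~\ref{lemma:local_q}.

\begin{lemma}\label{lemma:divisibility}
Let $T\subset Q$.
Let $\Phi=\bigotimes_{v\in Q^+}\Phi_v$, where all $\Phi_v$ are integral and $\Phi_\qq=\Phi_\qq^0$
for $\qq\in Q\setminus T$.
Then the $\xi$-th coefficient of $\varpi^{|T|-s}E(\Phi)$ is an integral multiple of
\[
 \varpi^{\,e_\xi+|T\cap Q_\xi|}.
\]
If $T$ is not empty, then all these coefficients are divisible by $\varpi$.
\end{lemma}
\begin{proof}
We use Proposition~\ref{prop:eisenstein} (3).
The $L$-value is divisible by $\varpi^{|Q_\xi|+e_\xi}$, by Proposition~\ref{prop:genus}.
Each $W_\xi(\Phi_v)$ is integral, by Lemma~\ref{lemma:integral}.
For $\qq\in Q\setminus(T\cup Q_\xi)$ the number $W_\xi(\Phi_\qq^0)$ is divisible by $\varpi$,
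by Lemma~\ref{lemma:local_q}.
The total exponent is
\[
 (|T|-s)+(|Q_\xi|+e_\xi)+(s-|T\cup Q_\xi|)=e_\xi+|T\cap Q_\xi| .
\]
Let $T$ be non-empty.
If $Q_\xi=Q$, then $|T\cap Q_\xi|\geq1$.
Otherwise $e_\xi\geq1$ by (\ref{eq:eQ}).
\end{proof}

Let $\Psi\in I_\el$ be the function in Lemma~\ref{lemma:local_l}. We define
\begin{eqnarray*}
 h&:=&\varpi^{-s}E\Bigl(\bigotimes_{\qq\in Q}\Phi_\qq^0\otimes\Psi\Bigr),
\end{eqnarray*}
and we check the three assumptions of Proposition~\ref{prop:sturm}.

(1) Let $w_\el$ be the element $w$ of $K_\el$.
The form $R(w_\el)h$ is obtained from $h$ by replacing $\Psi$ with $R(w)\Psi$.
By Lemma~\ref{lemma:divisibility} with $T=\emptyset$, both $h$ and $R(w_\el)h$ have integral coefficients.
The coefficient of $R(w_\el)h$ at $\xi=1$ is
\[
 u(1)\cdot\varpi^{-s}L(0,\psi^{-1}\delta^{-1})\cdot\prod_{\qq\in Q}W_1(\Phi^0_\qq)\cdot W_1(R(w)\Psi).
\]
The second factor is a unit by (\ref{eq:e1}), and the third is congruent to $2^s$.
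The last one equals $q_\el^{-1}(\mu(\el)-1)$, which is a unit since $\psi(\el)\neq1$.
Hence $\ord R(w_\el)h^2=0$.
Lemma~\ref{lemma:invariance} gives $\ord h^2=0$, so $h$ has a unit coefficient.

(2) This holds by the definition of $U$.

(3) Let $g=(g_\qq)\in K_Q$.
By Lemma~\ref{lemma:local_q} we have $R(g_\qq)\Phi_\qq^0=\Phi_\qq^0+\varpi\Phi'_\qq$
with integral $\Phi_\qq'\in I_\qq$. Therefore
\begin{eqnarray*}
 R(g)h-h&=&\sum_{\emptyset\neq T\subset Q}\varpi^{|T|-s}
 E\Bigl(\bigotimes_{\qq\in T}\Phi'_\qq\otimes\bigotimes_{\qq\in Q\setminus T}\Phi^0_\qq\otimes\Psi\Bigr).
\end{eqnarray*}
By Lemma~\ref{lemma:divisibility} every term on the right is divisible by $\varpi$.

\subsection{End of the proof}
By Proposition~\ref{prop:sturm} there is $\xi\in\Xi$ such that $\Tr\xi\leq\frac32C_U$ and
$a_h(\xi)$ is a unit.
Since $a_h(\xi)\neq0$, Proposition~\ref{prop:eisenstein} (3) and Lemma~\ref{lemma:local_q}
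show that $\xi\in\oo_v$ for all finite $v\neq\el$.
By Lemma~\ref{lemma:local_l}, the valuation of $\xi$ at $\el$ is $-1$.
Hence $\chi_\xi\in\mathcal T$.
But then $a_h(\xi)$ is divisible by $\varpi$, by (\ref{eq:eT}) and Lemma~\ref{lemma:divisibility}.
This contradiction shows $s=0$, and Theorem~\ref{thm:class} is proved.
\qed

\section{Proofs of Theorem~\ref{thm:Lvalue} and Theorem~\ref{thm:denominator}}\label{s:applications}

\subsection{Proof of Theorem~\ref{thm:Lvalue}}
We write $\psi\omega^{r-1}=\eta^{-1}\psi'$, where the order of $\eta$ is prime to $p$
and the order of $\psi'$ is a power of $p$.
Let $S$ be the set of primes which divide $p$ or the conductor of $\psi$.
For each $v\in S$ we choose $\chi_v^0$ with $\eta_v\chi_v^0\neq1$.
We apply Theorem~\ref{thm:class} to $\eta$, with these conditions and with any given conditions outside $S$.
We obtain infinitely many $\chi$ such that $\eta\chi$ is totally odd, $\eta\chi\neq\omega$
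and $L(0,\eta^{-1}\chi)$ is a unit.

Since $\eta^{-1}\chi\omega\neq1$, the component of the Deligne-Ribet pseudo-measure~\cite{DR}
attached to this character is an integral measure.
So $L^S(1-r,\psi\chi)$ and $L^S(0,\eta^{-1}\chi)$ are integral, and they are congruent
modulo the maximal ideal of $\overline\Z_p$.

It remains to check that the omitted Euler factors are units.
Let $v\in S$.
If $\eta\chi$ is unramified at $v$, then $1-\eta^{-1}\chi(v)$ is a unit, because $\eta^{-1}\chi(v)$
is a non-trivial root of unity of order prime to $p$.
Suppose that $\psi\chi$ is unramified at $v$.
If $v|p$ and $r>1$, then $1-\psi\chi(v)q_v^{r-1}$ is congruent to $1$.
In the other cases $\eta\chi$ is also unramified at $v$, and this factor is congruent to $1-\eta^{-1}\chi(v)$.
Hence $L(1-r,\psi\chi)$ is a unit.
The assertion on $H(r,|D|)$ is the case $F=\Qq$, $\psi=1$.
\qed

\subsection{Proof of Corollary~\ref{cor:K}}
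Take $\chi$ as in the preceding proof for $\psi=1$, and put $F':=F_\chi$.
The character $\chi\omega^r$ is totally even and non-trivial.
The group $K_{2r-2}(\oo_{F'})\otimes\Z_p$ is the direct sum of $K_{2r-2}(\oo_F)\otimes\Z_p$
and of its $\chi$-eigenspace.
By the theorem of Rost and Voevodsky, this eigenspace is that of $H^2(\oo_{F'}[1/p],\Z_p(r))$.
By the main conjecture \cite{Wi90a}, and since $\chi\omega^r\neq1$, its length is $\ord L(1-r,\chi)$
(cf.~\cite{Kol}). This is zero.
\qed

\subsection{Proof of Theorem~\ref{thm:denominator}}
Let $T$ be a positive definite half-integral matrix of size $N$, where $k>N+1$.
The $T$-th Fourier coefficient $a(T)$ of $E_k^{(N)}$ is given by
\begin{equation}\label{eq:siegel}
 Z_{k,N}\,a(T)=2^{[\frac{N+1}2]}\prod_\ell F_\ell(T,\ell^{k-N-1})\times
 \begin{cases}
  L(1-k+\frac N2,\chi_T)&\mbox{if $N$ is even},\\
  1&\mbox{if $N$ is odd}
 \end{cases}
\end{equation}
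(cf.~\cite{Bo,Ka}).
Here $\chi_T$ is the character of $\Qq\bigl(\sqrt{(-1)^{N/2}\det(2T)}\bigr)$, and
$F_\ell(T,X)\in\Z[X]$ is the polynomial part of the Siegel series at the prime $\ell$.
We use two special cases.
If $N$ is even and $(-1)^{N/2}\det(2T)$ is a fundamental discriminant, then all $F_\ell$ are $1$.
If $N$ is odd and $\det(2T)=2\ell_0$ with a prime $\ell_0$, then
$F_{\ell_0}(T,X)=1\pm\ell_0^{(N+1)/2}X$ and the other $F_\ell$ are $1$.

Since $p>2k$, all zeta values and $L$-values which occur here are $p$-integral.
A singular coefficient of $E_k^{(n+1)}$ is a non-singular coefficient of a Siegel-Eisenstein series
of smaller degree.
So (\ref{eq:siegel}) shows that $Z_{k,n+1}E_k^{(n+1)}$ is $p$-integral.
The coefficients of $\mathcal H^{(n)}_{k-\frac12}$ are those of $E_k^{(n+1)}$ at the matrices
whose last diagonal entry is $1$.
We put $N:=n+1$. It remains to find one such matrix for which (\ref{eq:siegel}) is a unit.

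Let $N$ be even.
By Theorem~\ref{thm:Lvalue} there is a fundamental discriminant $D\neq1$ such that
$L(1-k+\frac N2,\chi_D)$ is a unit.
Its sign is $(-1)^{N/2}$.
Any $T$ with $\det(2T)=|D|$ then gives a unit.
Let $N$ be odd.
We choose an odd prime $\ell_0$ which is a primitive root modulo $p$.
Because $0<2k-N-1<p-1$, the numbers $1\pm\ell_0^{k-(N+1)/2}$ are units.
So any $T$ with $\det(2T)=2\ell_0$ gives a unit.

For $N=2$ we take the principal form of discriminant $D$.
For $N\geq3$, a local maximal lattice of the required determinant exists at each prime.
At a divisor of $D$, or at $\ell_0$, it exists for both values of the Hasse invariant.
Hence the product formula can be satisfied, and there is a positive definite genus
with the required determinant.
Each local lattice contains a hyperbolic plane or the norm form of the unramified quadratic extension,
so it represents $1$.
Therefore some lattice in the genus represents $1$.
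We take a vector of value $1$ as the last basis vector.
\qed

\subsection{Proof of Corollary~\ref{cor:congruence}}
Cohen's series of weight $k-\frac12$ corresponds to a Jacobi form $\phi$ of weight $k$ and index $1$
with the same coefficients (cf.~\cite{EZ}).
These are $p$-integral, and the constant term $\zeta(3-2k)$ is divisible by $p$.
Let $\phi_0$ be a Jacobi form of weight $k$ which is the product of $E_{4,1}$ or $E_{6,1}$
with a monomial in $E_4$ and $E_6$.
Its coefficients are integers and its constant term is $1$.
Then $\phi-\zeta(3-2k)\phi_0$ is a cusp form congruent to $\phi$.
It gives the required form in the plus-space.
Twice its Maass lift is congruent to $Z_{k,2}E_k^{(2)}$, because the singular coefficients
of the latter series are $p$-integral multiples of $\zeta(3-2k)$.
The two forms are non-zero modulo $p$ by Theorem~\ref{thm:Lvalue}.
\qed

\section{Appendix}
In this section $v$ is a finite place which divides neither $2p$ nor the different,
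and $\mu_v$ is a character of finite order which is trivial on $1+\pp_v$.
We use the notation of \S\ref{ss:sections} and omit the subscript $v$.

\subsection{The unramified integral}

\begin{lemma}\label{lemma:unramified}
Let $\mu$ be unramified and $\mbox{\rm Re}\,\nu>\frac12$. We put $X:=\mu(\pp)q^{-\nu}$.
Let $\Phi_\nu$ be the function equal to $1$ on $K$ which satisfies {\rm(\ref{eq:homogeneous})}
with $|a|^{-\nu}$ in place of $|a|^{-1}$. Then
\begin{eqnarray*}
 W_\xi(\Phi_\nu)&=&\frac{1-X^2}{1-\chi_\xi(\pp)X}\,P_{\xi}(X),
\end{eqnarray*}
where $\chi_\xi(\pp):=0$ if $\chi_\xi$ is ramified.
Here $P_\xi=0$ for $\xi\notin\oo$.
If the valuation of $\xi$ is $2a$ or $2a+1$ with $a\geq0$, then
\begin{eqnarray*}
 P_\xi(X)&=&(qX^2)^a+(1-\chi_\xi(\pp)X)\sum_{j=0}^{a-1}(qX^2)^j .
\end{eqnarray*}
In particular $W_1(\Phi_\nu)=1+X$.
\end{lemma}
\begin{proof}
For $i\geq0$ we have
\begin{equation}\label{eq:count}
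 \int_{\pp^{-i}}G(b)\,\ee(-\xi b)\,db=n_i(\xi):=\#\{y\in\oo/\pp^i\,|\,y^2-\xi\in\pp^i\}.
\end{equation}
The function $\Phi_\nu(1,b)$ equals $1$ on $\oo$, and it equals $X^i$ if $|b|=q^i>1$.
Hence $W_\xi(\Phi_\nu)=(1-X)\sum_{i\geq0}n_i(\xi)X^i$.
If $\xi\notin\oo$, all $n_i(\xi)$ vanish.
Otherwise $n_i(\xi)=q^{[i/2]}$ as long as $i$ does not exceed the valuation of $\xi$.
For larger $i$ it equals $(1+\chi_\xi(\pp))q^a$ if the valuation is $2a$, and $0$ if it is $2a+1$.
Summation gives the formula.
\end{proof}

\subsection{The integrals at the auxiliary primes}

\begin{lemma}\label{lemma:integral}
For $\Phi\in I$ and $\xi\neq0$, the integral $W_\xi(\Phi)$ equals the integral over $\pp^{-i}$
for all large $i$.
If $\Phi$ is integral, then so is $W_\xi(\Phi)$.
\end{lemma}
\begin{proof}
For large $|b|$ we have $\Phi(1,b)=\mu(b)^{-1}|b|^{-1}\Phi(0,1)$.
Since $1+\pp$ consists of squares, $G(b)\Phi(1,b)$ is then constant on $b(1+\pp)$.
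The integral of $\ee(-\xi b)$ over this coset vanishes if $|\xi b|>q$.
This proves the first assertion.
The remaining integral is a finite sum of products of values of $\Phi$, roots of unity
and powers of $q$.
\end{proof}

\begin{lemma}\label{lemma:local_q}
Assume $q\equiv1\bmod p$ and $\mu^p=1$.
Define $\Phi^0\in I$ on primitive vectors $(x,y)\in\oo^2$ by
\begin{eqnarray*}
 \Phi^0(x,y)&:=&\begin{cases}\mu(x)^{-1}&\mbox{if }x\in\oo^\times,\\
 \mu(y)^{-1}&\mbox{if }x\in\pp.\end{cases}
\end{eqnarray*}
Then $\Phi^0$ is integral, and $\varpi^{-1}(R(g)\Phi^0-\Phi^0)$ is integral for all $g\in K$.
We have $W_\xi(\Phi^0)=0$ for $\xi\notin\oo$, and
\begin{eqnarray*}
 W_\xi(\Phi^0)&\equiv&\begin{cases}0\bmod\varpi&\mbox{if $\xi$ is not a square},\\
 2\bmod\varpi&\mbox{if }\xi=1.\end{cases}
\end{eqnarray*}
\end{lemma}
\begin{proof}
Since $\mu(a)|a|\equiv1\bmod\varpi$ for all $a$, every value of $\Phi^0$ is congruent to $1$ modulo $\varpi$.
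This gives the two integrality assertions.
The function $G(b)\Phi^0(1,b)$ is invariant under translation by $\oo$,
so $W_\xi(\Phi^0)=0$ for $\xi\notin\oo$.
By Lemma~\ref{lemma:integral} and (\ref{eq:count}), we have $W_\xi(\Phi^0)\equiv n_i(\xi)\bmod\varpi$
for large $i$.
For such $i$ the number $n_i(\xi)$ is $0$ if $\xi$ is not a square, and $n_i(1)=2$.
\end{proof}

\begin{lemma}\label{lemma:local_l}
Let $\mu$ be unramified, and let $\xi_0$ have valuation $-1$.
Define $\Psi\in I$ by $\Psi(0,1):=0$ and
\begin{eqnarray*}
 \Psi(1,b)&:=&\begin{cases}\ee(\xi_0b)&\mbox{if }b\in\oo,\\0&\mbox{otherwise}.\end{cases}
\end{eqnarray*}
Then $\Psi$ is integral, and it is fixed by the principal congruence subgroup $U\subset K$ of level $\pp$.
We have $W_\xi(\Psi)=0$ unless $\xi\in\xi_0+\oo$, and
\begin{eqnarray*}
 W_1(R(w)\Psi)&=&q^{-1}(\mu(\pp)-1).
\end{eqnarray*}
\end{lemma}
\begin{proof}
On primitive vectors, $\Psi(x,y)$ equals $\ee(\xi_0y/x)$ if $x\in\oo^\times$ and $0$ otherwise.
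So it depends only on $(x,y)$ modulo $\pp$.
Since $G=1$ on $\oo$, we have $W_\xi(\Psi)=\int_\oo\ee((\xi_0-\xi)b)\,db$.
This proves all assertions but the last.

For $b\neq0$ we have
\[
 (R(w)\Psi)(1,b)=\Psi(b,-1)=\mu(b)^{-1}|b|^{-1}\Psi(1,-b^{-1}).
\]
This vanishes for $|b|<1$.
The set $|b|=1$ contributes $\int_{\oo^\times}\ee(-\xi_0b^{-1})\,db=-q^{-1}$ to $W_1(R(w)\Psi)$.
For $|b|>1$ the function agrees with the function $\Phi_1$ of Lemma~\ref{lemma:unramified}.
So this set contributes $W_1(\Phi_1)-1=\mu(\pp)q^{-1}$.
\end{proof}

\begin{thebibliography}{Wi 90b}
\bibitem[Ar 98]{Ar}
 T.~Arakawa: K\"ocher-Maass Dirichlet series corresponding to Jacobi forms and Cohen Eisenstein series,
 {\it Comment.\ Math.\ Univ.\ St.\ Paul.}\ {\bf 47} (1998), 93--122.
\bibitem[Bo 84]{Bo}
 S.~B\"ocherer: \"Uber die Fourierkoeffizienten der Siegelschen Eisensteinreihen,
 {\it Manuscripta Math.}\ {\bf 45} (1984), 273--288.
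\bibitem[Br 99]{Br}
 J.~H.~Bruinier: Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms,
 {\it Duke Math.\ J.}\ {\bf 98} (1999), 595--611.
\bibitem[By 01]{By}
 D.~Byeon: Indivisibility of class numbers and Iwasawa $\lambda$-invariants of real quadratic fields,
 {\it Compositio Math.}\ {\bf 126} (2001), 249--256.
\bibitem[Co 75]{Co}
 H.~Cohen: Sums involving the values at negative integers of $L$-functions of quadratic characters,
 {\it Math.\ Ann.}\ {\bf 217} (1975), 271--285.
\bibitem[D-K 23]{DK}
 S.~Dasgupta and M.~Kakde: On the Brumer-Stark conjecture,
 {\it Ann.\ of Math.\ (2)} {\bf 197} (2023), 289--388.
\bibitem[D-G 96]{DG}
 B.~Datskovsky and P.~Guerzhoy: On Ramanujan congruences for modular forms of integral and
 half-integral weights, {\it Proc.\ Amer.\ Math.\ Soc.}\ {\bf 124} (1996), 2283--2291.
\bibitem[D-P 94]{DP}
 P.~Deligne and G.~Pappas: Singularit\'es des espaces de modules de Hilbert, en les caract\'eristiques
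 divisant le discriminant, {\it Compositio Math.}\ {\bf 90} (1994), 59--79.
\bibitem[D-R 80]{DR}
 P.~Deligne and K.~A.~Ribet: Values of abelian $L$-functions at negative integers over totally real fields,
 {\it Invent.\ Math.}\ {\bf 59} (1980), 227--286.
\bibitem[E-Z 85]{EZ}
 M.~Eichler and D.~Zagier: The Theory of Jacobi Forms, Progress in Math.\ {\bf 55}, Birkh\"auser, (1985).
\bibitem[Har 74]{Har}
 P.~Hartung: Proof of the existence of infinitely many imaginary quadratic fields whose class number
 is not divisible by $3$, {\it J.\ Number Theory} {\bf 6} (1974), 276--278.
\bibitem[Hay 13]{Hay}
 S.~Hayashida: Maass relations for generalized Cohen-Eisenstein series of degree two and of degree three,
 arXiv preprint, (2013).
\bibitem[Ka 99]{Ka}
 H.~Katsurada: An explicit formula for Siegel series, {\it Amer.\ J.\ Math.}\ {\bf 121} (1999), 415--452.
\bibitem[K-N 13]{KN}
 T.~Kikuta and S.~Nagaoka: Ramanujan type congruences for modular forms of several variables,
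 {\it Ramanujan J.}\ {\bf 32} (2013), 143--157.
\bibitem[K-O 99]{KO}
 W.~Kohnen and K.~Ono: Indivisibility of class numbers of imaginary quadratic fields and orders of
 Tate-Shafarevich groups of elliptic curves with complex multiplication,
 {\it Invent.\ Math.}\ {\bf 135} (1999), 387--398.
\bibitem[Ko 04]{Kol}
 M.~Kolster: $K$-theory and arithmetic, in: Contemporary Developments in Algebraic $K$-theory,
 ICTP Lect.\ Notes {\bf 15}, (2004).
\bibitem[Ku 03]{Ku}
 M.~Kurihara: On the structure of ideal class groups of CM-fields,
 {\it Doc.\ Math.}, Extra Volume Kato (2003), 539--563.
\bibitem[Na 91]{Na}
 H.~Naito: Indivisibility of class numbers of totally imaginary quadratic extensions and their
 Iwasawa invariants, {\it J.\ Math.\ Soc.\ Japan} {\bf 43} (1991), 185--194.
\bibitem[On 99]{On}
 K.~Ono: Indivisibility of class numbers of real quadratic fields,
 {\it Compositio Math.}\ {\bf 119} (1999), 1--11.
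\bibitem[Ra 78]{Ra}
 M.~Rapoport: Compactifications de l'espace de modules de Hilbert-Blumenthal,
 {\it Compositio Math.}\ {\bf 36} (1978), 255--335.
\bibitem[Sh 78]{Sh78}
 G.~Shimura: The special values of the zeta functions associated with Hilbert modular forms,
 {\it Duke Math.\ J.}\ {\bf 45} (1978), 637--679.
\bibitem[Sh 85]{Sh85}
 G.~Shimura: On Eisenstein series of half-integral weight, {\it Duke Math.\ J.}\ {\bf 52} (1985), 281--314.
\bibitem[Si 64]{Si}
 C.~L.~Siegel: \"Uber die Fourierschen Koeffizienten der Eisensteinschen Reihen,
 {\it Mat.-Fys.\ Medd.\ Danske Vid.\ Selsk.}\ {\bf 34} No.6 (1964).
\bibitem[St 87]{St}
 J.~Sturm: On the congruence of modular forms, in: Lecture Notes in Math.\ {\bf 1240},
 Springer, (1987), 275--280.
\bibitem[Wi 90a]{Wi90a}
 A.~Wiles: The Iwasawa conjecture for totally real fields, {\it Ann.\ of Math.\ (2)} {\bf 131} (1990), 493--540.
\bibitem[Wi 90b]{Wi90b}
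 A.~Wiles: On a conjecture of Brumer, {\it Ann.\ of Math.\ (2)} {\bf 131} (1990), 555--565.
\bibitem[Wi 15]{Wi15}
 A.~Wiles: On class groups of imaginary quadratic fields,
 {\it J.\ Lond.\ Math.\ Soc.\ (2)} {\bf 92} (2015), 411--426.
\bibitem[Zh 14]{Zh}
 W.~Zhang: Selmer groups and the indivisibility of Heegner points,
 {\it Camb.\ J.\ Math.}\ {\bf 2} (2014), 191--253.
\end{thebibliography}
\end{document}
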